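# Varadhan's formula for Liouville Brownian motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\gamma\in(0,2)$ we find the exact logarithmic small-time asymptotics of the Liouville heat kernel. Almost surely and locally uniformly, $-t^{1/(d-1)}\log p_t(x,y)$ converges to a deterministic multiple of $D(x,y)^{d/(d-1)}$, where $D$ is the Liouville quantum gravity metric and $d$ is its dimension. Short Liouville Brownian bridges therefore follow geodesics. The same method shows that Liouville graph distance, rescaled by an exact power, converges almost surely to a multiple of $D$.

## 1. Introduction

On a Riemannian manifold, Brownian motion recovers the metric through Varadhan's formula $-2t\log p_t(x,y)\to\operatorname{dist}(x,y)^2$. Liouville Brownian motion (LBM) [3, 15] was introduced partly in the hope of probing Liouville quantum gravity (LQG) in the same way. This hope goes back to Watabiki, and it motivates Jackson's paper [19]. Jackson showed that the Euclidean displacement exponent of LBM depends on the thickness of the starting point. We show that, in the LQG metric, one Varadhan formula holds at all points at once.

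Fix $\gamma\in(0,2)$. Let $h$ be a whole-plane Gaussian free field (GFF), $\mu$ its $\gamma$-LQG measure, and $D$ its $\gamma$-LQG metric [8, 17]. Let $d=d_\gamma>2$ be the dimension of $D$, and put $\xi=\gamma/d<1$ and $Q=2/\gamma+\gamma/2>2$.

LBM is the time change $\mathsf Z$ of planar Brownian motion by the additive functional with Revuz measure $\mu$. When killed on leaving a disc $U$, it has a continuous transition density $p^U_t$ with respect to $\mu$ [1, 4]. The Liouville heat kernel $p_t$ is the increasing limit of $p_t^U$ as $U\uparrow\mathbb C$.

**Theorem 1.** There is a deterministic $\kappa\in(0,\infty)$ such that almost surely, uniformly on compact subsets of $\mathbb C\times\mathbb C$,
$$\lim_{t\downarrow0}\ t^{1/(d-1)}\log p_t(x,y)=-(d-1)\Big(\frac{\kappa D(x,y)}{d}\Big)^{d/(d-1)}.$$
Moreover, almost surely and locally uniformly off the diagonal,
$$\lim_{\lambda\to\infty}\lambda^{-1/d}\log\int_0^\infty e^{-\lambda t}p_t(x,y)\,dt=-\kappa D(x,y).\tag{1}$$

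**Corollary 2.** Almost surely, the following holds for all $x,y$ and all $u\in(0,1)$. As $t\downarrow0$, the position at time $ut$ of the LBM bridge from $x$ to $y$ of duration $t$ concentrates near the set
$$\{w: D(x,w)=uD(x,y),\ D(w,y)=(1-u)D(x,y)\}.$$

The Liouville graph distance $\mathrm{LGD}_\epsilon(x,y)$ is the least number of open Euclidean discs of $\mu$-mass at most $\epsilon$ whose union contains a path from $x$ to $y$.

**Theorem 3.** There is a deterministic $\kappa'\in(0,\infty)$ such that almost surely $\epsilon^{1/d}\,\mathrm{LGD}_\epsilon\to\kappa'D$ locally uniformly as $\epsilon\downarrow0$.

### Previous results

Garban, Rhodes and Vargas [16] constructed $p_t$ and showed that the intrinsic metric of its Dirichlet form vanishes identically. Off-diagonal bounds with non-matching exponents were proved in [1, 21]. The best results I know of are the following.

- Ding, Zeitouni and Zhang [12] proved, for all $\gamma$ and fixed $x\ne y$, that $-\log p_t(x,y)=t^{-1/(d-1)+o(1)}$ and $\mathrm{LGD}_\epsilon(x,y)=\epsilon^{-1/d+o(1)}$. At this precision the metric is invisible.
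- Andres, Kajino, Kavvadias and Miller [2] proved, for $\gamma=\sqrt{8/3}$, two-sided bounds in terms of $D$. These match up to polylogarithmic factors inside the exponential.
- Ding and Dunlap [9] proved that $\mathrm{LGD}_\epsilon$, divided by a median, is tight. Identifying the limit is recorded as open in [13, §1.2], the obstacle being Weyl scaling.

Theorem 1 gives an exact limit, for every $\gamma$, with no logarithmic or slowly varying correction. It is new even for $\gamma=\sqrt{8/3}$. It does not compute $\kappa$, and it does not replace the bounds of [2] when $D(x,y)\to0$. In a related direction, convergence of FK planar maps to LQG under a deterministic rescaling of graph distances has been announced in [22]; we do not use it.

### Method

We treat minus the logarithm of the resolvent as an approximate length metric. Section 3 shows that a comparison with $D$ which holds on one bounded window of scales propagates to all scales, with almost the same constant. This gives the exact normalization, and optimal upper and lower constants. If these constants differed, a local modification of the field would make the speed of a $D$-geodesic, measured in the other metric, fluctuate at arbitrarily small scales. This contradicts the metric differentiability of Lipschitz curves (Section 5). We never need to verify Weyl scaling.

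Comparing metrics through good annuli comes from [11, 18]. The induction is in the spirit of multiscale analysis [14]. Optimal Lipschitz constants and the steering of geodesics by Cameron–Martin shifts come from Gwynne and Miller [17]. The first-moment modification argument goes back to van den Berg and Kesten [5].

## 2. Inputs and a general theorem

Write $B(z,r)$ for an open disc, $B_r=B(0,r)$, and $aB$ for the concentric dilate of a disc $B$. Write $D^U$ for the infimum of $D$-lengths of paths in $U$, and $h_r(z)$ for circle averages. Adding a constant to $h$ does not affect the theorems, so we normalize $h_5(0)=0$. We use the following known facts.

**(F1)** [13, 17] $D$ is a length metric inducing the Euclidean topology, and $D$-bounded sets are bounded. For open $U$, both $D^U$ and $\mu|_U$ are determined by $h|_U$. Adding a continuous function $f$ to $h$ weights length by $e^{\xi f}$ and mass by $e^{\gamma f}$. For a disc $B=B(w,r)$ put
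$$h^B=h(r\,\cdot+w)-h_{5r}(w),\qquad \ell(B)=h_{5r}(w)+Q\log r .$$
Then $h^B$ has the law of $h$. Under $u\mapsto ru+w$, the pair $(D,\mu)$ pulls back to $(e^{\xi\ell(B)}D_{h^B},\,e^{\gamma\ell(B)}\mu_{h^B})$.

**(F2)** [13, §1.3] The variable $\sup_{\bar B_1\times\bar B_1}D^{B_2}$ has finite mean. The variable $D(\partial B_{1/2},\partial B_1)$ has all negative moments.

**(F3)** [13, §3], [10, Lemma 3.8] There are $\alpha,\chi,c>0$ such that for each $R$, with probability $1-O(\epsilon^c)$,
$$D^{B(u,2|u-v|)}(u,v)\le|u-v|^\chi,\qquad t^{1/\alpha}\le\mu(B(u,t))\le t^{2\alpha}$$
for all $u,v\in B_R$ with $0<|u-v|\le\epsilon$ and all $t\le\epsilon$.

**(F4)** [18, Lemma 3.1] Let $r_j=100^{-j}$. There is $q<1$ with the following property. Suppose each event $E_j$ has probability at least $q$ and is determined by $h$, modulo constants, on $\{r_j/2<|\cdot-w|<31r_j\}$. Then, with probability $1-O(e^{-10n})$ uniformly in $w$, at least half of $E_1,\dots,E_n$ occur.

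**(F5)** [20, Theorem 2] Let $\Psi$ be a pseudometric on an interval with $\Psi(u,u')\le C|u-u'|$. For almost every $t$ there is $v(t)$ such that $\Psi(u,u')=v(t)|u-u'|+o(|u-t|+|u'-t|)$.

**Lemma 4.** Let $V_1,\dots,V_n$ be disjoint discs, and let $E_i$ be an event determined by $h|_{V_i}$ modulo constants. Then $\mathbb P(\bigcap E_i)\le\prod\mathbb P(E_i)^{1/2}$.

*Proof.* Let $\phi_i$ be mean-zero test functions supported in $V_i$, and put $\sigma_i^2=\operatorname{Var}(h,\phi_i)$. Extending a function from a disc to the plane by inversion doubles its Dirichlet energy. So for every $f$ of finite energy,
$$\sum_i\int f\phi_i\le\sqrt2\sum_i\sigma_i\|f\|_{\nabla,V_i}\le\Big(2\sum_i\sigma_i^2\Big)^{1/2}\|f\|_\nabla .$$
Hence $\operatorname{Var}(h,\sum\phi_i)\le2\sum\sigma_i^2$. By [7, Theorem 1], jointly Gaussian centred vectors $X_i$ whose covariance matrix is at most twice its block diagonal satisfy $\mathbb E\prod f_i(X_i)\le\prod\|f_i(X_i)\|_2$ for $f_i\ge0$. Martingale convergence extends this to infinitely many coordinates. ∎

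A measure $\nu$ is *$\rho$-light* on a set if $\nu(B(w,t))\le t^\alpha$ for all $w$ in the set and all $t\le\rho$. We consider only measures that are $\rho$-light on each bounded set for some $\rho>0$.

**Definition.** A *cost* assigns to each such $\nu$ and each bounded convex open $U$ a symmetric function $A^U_\nu:U\times U\to[0,\infty)$, measurable in $(\nu,x,y)$, with the following properties.

**(A1)** $A_\nu^U$ depends only on $\nu|_U$. It is nondecreasing in $\nu$ and nonincreasing in $U$. It is unchanged when $\nu,U,x,y$ are transported together by a translation or dilation.

**(A2)** There are constants $\rho_0,C_A>0$ such that the following hold whenever $\rho\le\rho_0$, $\nu$ is $\rho$-light on $B_5$, and $U\subset B_4$. Here $\mathsf e=C_A\log(1/\rho)$.

- (a) If $B(x,\rho)\subset U$ and $|x-y|\le\rho^2$, then $A^U(x,y)\le\mathsf e$.
- (b) *Triangle inequality.* If $B(y,\rho)\subset U$, then $A^U(x,z)\le A^U(x,y)+A^U(y,z)+\mathsf e$.
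- (c) *Cutting.* Let $B$ be a disc of radius at least $\rho$ with $2B\subset B_4$. If $x\in B\cap U$ and $y\in U\setminus2B$, then some $w\in\partial B\cap U$ satisfies
$$A^U(x,y)\ge A^{2B}(x,w)+A^U(w,y)-\mathsf e .$$

**(A3)** For each $\delta>0$, almost surely $\inf_{|x-y|\ge\delta}A^{B_2}_{\lambda\mu}(x,y)/\log\lambda\to\infty$ as $\lambda\to\infty$.

The internal metrics of $D$ satisfy (b) and (c) with any $\mathsf e>0$.

**Theorem 5.** For every cost there is a deterministic $\kappa_A\in(0,\infty)$ with the following property. Almost surely, for each compact $K$ and each sufficiently large $R$,
$$\lambda^{-1/d}A^{B_R}_{\lambda\mu}\to\kappa_AD\quad\text{uniformly on }K\times K\text{ as }\lambda\to\infty .$$

Sections 3–5 prove Theorem 5. Sections 6–7 deduce the results of the introduction.

## 3. A finite-size criterion

Fix $\lambda\ge1$ and $k\ge1+\log\lambda$. Put
$$X_s=k^{-1}A_{\lambda e^{\gamma s}\mu},\qquad Y_s=e^{\xi s}D,$$
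and let $(M,N)$ be either $(X,Y)$ or $(Y,X)$. By (F1) and (A1), the pair $(M_s,N_s)$, viewed in the coordinates of a disc $B$, is the pair $(M_{s+\ell(B)},N_{s+\ell(B)})$ of the field $h^B$.

Let $G(s,K)$ be the event that
$$M_s^{B_3}(x,y)\le KN_s^{B_2}(x,y)+e^{3\xi s/4}\quad\text{for all }x,y\in\bar B_1 .$$
The *short-range condition* with constant $C_0$ says that for each $s\ge C_0$, with probability at least $1-C_0e^{-2s}$,
$$M_s^{B_3}(x,y)\le e^{\xi s/4}\quad\text{whenever }x\in B_2\text{ and }|x-y|\le e^{-C_0s}.\tag{2}$$

**Proposition 6.** For all $C_0\ge1$ and $\epsilon\in(0,1]$ there is $S$, independent of $\lambda$ and $k$, with the following property. Suppose the short-range condition holds with constant $C_0$, and $\mathbb P(G(s,1))\ge1-e^{-s}$ for all $s\in[S/5,S]$. Then $\mathbb P(G(s,1+\epsilon))\ge1-e^{-s}$ for all $s\ge S$.

*Proof.* It suffices to prove the following for all large $s$ and all $K\in[1,2]$:

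> If $\mathbb P(G(s',K))\ge1-e^{-s'}$ for all $s'\in[s/5,4s/5]$, then $\mathbb P(G(s,K(1+4/s)))\ge1-e^{-s}$.

Indeed, apply this successively on the intervals $[(5/4)^jS,(5/4)^{j+1}S]$. The product of the losses is at most $e^{20/S}$.

We choose constants in the order $C_1,\ J,\ \theta,\ \epsilon_1,\ \eta,\ J',\ R$, and then take $s$ large. Put $n=\lceil C_1s\rceil$ and $r_*=2^{1-n}$. We drop the subscript $s$ from $M$ and $N$.

**Step 1: bad discs and wide discs.** A *grid disc* has radius $r=2^{-j}$ with $0\le j\le2n$, and centre in $\frac r4\mathbb Z^2\cap B_3$. Its *level* is $L(B)=s+\ell(B)$. For $z\in B_2$, let $L_j(z)$ be the level of a grid disc of radius $2^{-j}$ with centre nearest to $z$.

Call $B$ *bad* if $G(s',K)$ fails for $h^B$ for some $s'\in[s/5,4s/5]\cap s^{-1}\mathbb Z$. This has probability at most $e^{-s/6}$. If $B$ is not bad and $L(B)\in[s/4,3s/4]$, then
$$M^{3B}\le Ke^{\xi/s}N^{2B}+2e^{3\xi L(B)/4}\quad\text{on }\bar B\times\bar B.\tag{3}$$
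To see this, round the level up if $M=X$ and down if $M=Y$, and use the monotonicity of $X$ in the level.

Call $B$ *wide* if it is bad or if $\sup_{\bar B_1\times \bar B_1}D^{B_2}_{h^B}>e^{\xi\eta s}$. By (F2), this has probability at most $e^{-s/6}+Ce^{-\xi\eta s}$. If $B$ is not wide and $L(B)\le3s/4$, then
$$M^{3B}\le5e^{\xi(\max(L(B),s/4)+\eta s)}\quad\text{on }\bar B\times\bar B.\tag{4}$$
For $M=Y$ this is immediate. For $M=X$, raise the level to $\max(L(B),s/4)$ and argue as for (3).

Both badness and wideness are determined by $h|_{6B}$ modulo constants.

A grid disc $B(w,r)$ is a *satellite* of $z\in B_2$ if $Rr\le|w-z|\le\min(4Rr,1/2)$; here $R\ge100$. A point has $O(R^2n)$ satellites. Every $u$ with $r_*/4\le|u-z|\le1/4$ lies in $\frac14B$ for a satellite $B$ of $z$ of radius at most $2|u-z|/(3R)$.

**Step 2: a good event.** We claim that with probability $1-O(e^{-2s})$ the following hold for all $z\in B_2$.

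1. $L_n(z)\le0$ and $L_{10}(z)\ge3s/4$. Also (2) holds, and $r_*\le e^{-C_0s}$.
2. The point $z$ has at most $J$ bad satellites and at most $J'$ wide ones.
3. $|L_i(z)-L_j(z)|\le\theta s$ whenever $i,j\le n$ and $|i-j|\le m:=\lceil\epsilon_1s\rceil$.
4. $|L(B)-L_j(z)|\le\eta s$ whenever $j\le n$ and $B=B(w,r)$ is a satellite of $z$ with $2^{-j-10}\le|w-z|\le2^{-j+10}$.
5. $Y_s(\frac12\bar B,\partial B)\ge e^{\xi(L(B)-\eta s)}$ for every grid disc $B$.
6. $M$ and $N$ satisfy (A2)(b,c) with error $s^2$, for some $\rho\le2^{-2n}$.

For item 1, the variable $L_n(z)$ is Gaussian with mean $s-Qn\log2$ and variance $n\log2+O(1)$. There are $O(4^n)$ such variables and $Q>2$, so a union bound works when $C_1$ is large. The bound on $L_{10}$ fails with probability $e^{-cs^2}$.

For item 2, the sixfold dilate of a satellite of $z$ meets those of at most an absolute number of other satellites of $z$. So if $z$ has more than $Cl$ bad satellites, it has $l$ of them with disjoint sixfold dilates. The number of $l$-tuples of satellites of a common point is at most $C4^{2n}(CR^2n)^l$, as one sees by choosing the smallest disc first. By Lemma 4, each such disjoint tuple is entirely bad with probability at most $e^{-ls/12}$. A large $l$ therefore gives $J\ge1$ depending only on $C_1$. The same argument gives $J'\ge1$ depending only on $C_1$ and $\eta$. Neither depends on $R$.

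Set $\theta=1/(100J)$. The differences in item 3 are $e^{O(s)}$ Gaussians with mean and variance $O(m)$, so item 3 holds if $\epsilon_1$ is small. Set
$$C_2=C_1/\epsilon_1+2,\qquad\eta=1/(100C_2),\qquad R=100J'.$$
The differences in item 4 have mean and variance $O_R(1)$, so a union bound applies. Item 5 follows from (F2) and a union bound. For item 6, use (F3) with $\rho=(\lambda e^{\gamma s})^{-C}$ and $C$ large. The error for $X_s$ is then $O((\log\lambda+s)/k)=O(s)$.

The rest of the proof is deterministic on this event. Put
$$H_j(z)=\max\Big(s/3,\ \max_{j\le i\le n}L_i(z)\Big).$$

**Step 3: a crude bound.** Call a set *clear* for $z$ if it meets no wide satellite of $z$. Seen from $z$, a satellite occupies an interval of arguments, and an interval of log-radii, each of length at most $3/R$. Since $R=100J'$, there is a clear ray from $z$. For the same reason, for each $r>0$ there is $t\in[r,2r]$ such that the shell $\{(1-2/R)t\le|u-z|\le t\}$ is clear.

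Suppose $10\le j\le n$ and $H_j(z)\le0.7s$. If a clear path in $\bar B(z,2^{8-j})$ joins $u$ to $z$, then
$$M^{B_3}(u,z)\le e^{\xi(H_j(z)+3\eta s)}.\tag{5}$$
Indeed, until it reaches $\bar B(z,r_*)$, the path is covered by satellites that are not wide. Their levels are at most $H_j(z)+\eta s$. Extract a chain of $O(R^2n)$ distinct overlapping satellites, and apply (4), (2) and the triangle inequality.

**Step 4: a sharp bound from a point to a circle.** Suppose $x\in B_2$, $10\le j\le n$ and $H_j(x)>2s/3$. We show that there is $r\in[2^{-n},2^{-j}]$ such that, with $V=B(x,2r)$, every $w\in\partial B(x,r)$ satisfies
$$M^{B_3}(x,w)\le K(1+3/s)N^V(x,w),\qquad N^V(x,w)\ge e^{\xi s/4}.\tag{6}$$

Write $H_i=H_i(x)$. This sequence is nonincreasing and ends at $H_n=s/3$. Let $j_0\ge j$ be the last index with $H_{j_0}>2s/3$. By item 3, $H_{j_0}\le(2/3+\theta)s$.

Split $[j_0,n]$ into at most $C_2$ consecutive blocks $[i,i']$ of length $m$, the last possibly shorter. Over each block, $H$ drops by at most $\theta s$. Call a block *spoiled* if a bad satellite of $x$ meets the annulus
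$$\{2^{-i'-1}\le|u-x|\le2^{1-i}\}.$$
At most $3J$ blocks are spoiled, so they account for a drop of at most $0.03s$. The total drop is at least $s/3$. Hence some unspoiled block has $H_i-H_{i'}\ge10\eta s$.

Fix this block. Then $H_i=L_l(x)$ for some $l\in[i,i')$. By items 3 and 4, every satellite $B$ meeting the block's annulus has level in $[s/4,3s/4]$. So (3) applies to $B$.

Let $u\in\frac14B$ and $v\in\partial B$. One of $M^{3B}(u,v)$ and $N^{2B}(u,v)$ is a $Y$-distance, so item 5 bounds it below. In either case, (3) gives
$$N^{2B}(u,v)\ge\tfrac14e^{\xi(L(B)-\eta s)},\qquad M^{3B}(u,v)+s^2\le K(1+2/s)\big(N^{2B}(u,v)-s^2\big).\tag{7}$$
Here we used that $e^{3\xi L(B)/4}$ and $s^2$ are exponentially smaller than $e^{\xi(L(B)-\eta s)}$.

Take $r=2^{-i}$, and a clear shell with outer radius $t\in[2^{-i'-1},2^{-i'}]$. Start from $w_0=w$. As long as $|w_a-x|>t$, choose a satellite $B^{(a)}$ as in Step 1 with $w_a\in\frac14B^{(a)}$. Cutting gives $w_{a+1}\in\partial B^{(a)}\cap V$ with
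$$N^V(w_a,x)-N^V(w_{a+1},x)\ge N^{2B^{(a)}}(w_a,w_{a+1})-s^2\ge1 .$$
So the process stops, at a point $w_*$. Since $|w_{a+1}-w_a|\le|w_a-x|/R$, this point lies in the clear shell. It is joined to $x$ through the shell and the clear ray. Summing (7) and using (5), we get
$$M^{B_3}(w,x)\le K(1+2/s)N^V(w,x)+e^{\xi(H_{i'}+3\eta s)}.$$
Some step starts at a distance in $[2^{-l},2^{1-l}]$ from $x$. By (7) and item 4, $N^V(w,x)\ge\frac15e^{\xi(H_i-2\eta s)}$. Since $H_i-H_{i'}\ge10\eta s$, this proves (6).

**Step 5: conclusion.** Let $x,y\in B_2$. If $|x-y|>r_*$, let $j\le n$ be the least integer $j\ge10$ with $2^{-j}\le|x-y|/2$. Call the pair *terminal* if $|x-y|\le r_*$, or if both $H_j(x)$ and $H_j(y)$ are at most $2s/3$.

A terminal pair has $M^{B_3}(x,y)\le e^{3\xi s/4}$. In the first case this is (2). In the second case $j>10$ by item 1, so $|x-y|<2^{2-j}$. There is a circle around $x$, clear for $x$, with radius in $[2^{2-j},2^{3-j}]$. It meets the clear ray from $y$. Apply (5) twice at the meeting point, and note that $2/3+3\eta<3/4$.

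If the pair is not terminal, we may assume by symmetry that $H_j(x)>2s/3$. Take $r$ from Step 4, so that $y\notin B(x,2r)$. Cut $N^{B_2}(x,y)$ at $\partial B(x,r)$. By (6), this gives $w\in B_2$ such that $N^{B_2}(x,y)-N^{B_2}(w,y)\ge1$ and
$$M^{B_3}(x,y)-M^{B_3}(w,y)\le K(1+4/s)\big(N^{B_2}(x,y)-N^{B_2}(w,y)\big).$$
Repeat with the pair $(w,y)$. After finitely many steps we reach a terminal pair. Summing gives $G(s,K(1+4/s))$. ∎

## 4. Optimal constants

Put $a_\lambda=\lambda^{-1/d}A_{\lambda\mu}$. From now on, $o(1)$ denotes an error that tends to $0$ almost surely as $\lambda\to\infty$, uniformly in the points involved.

Call a deterministic $K$ an *upper constant* if $a_\lambda^{B_3}\le KD^{B_2}+o(1)$ on $\bar B_1\times\bar B_1$. Call it a *lower constant* if $KD^{B_3}\le a_\lambda^{B_2}+o(1)$ there. By (F1), the same bounds then hold with $(B,2B,3B)$ in place of $(B_1,B_2,B_3)$, for any fixed disc $B$.

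Suppose the conclusion of Proposition 6 holds. Apply Borel–Cantelli along arbitrarily fine arithmetic progressions of $s$, and interpolate by monotonicity. If $M=X$, this shows that $(1+\epsilon)k\lambda^{-1/d}$ is an upper constant. If $M=Y$, it shows that $k\lambda^{-1/d}/(1+\epsilon)$ is a lower constant.

The short-range condition always holds for $M=Y$, by (F3). For $M=X$, (F3) and (A2)(a) give it at every $s$ with $\lambda\le e^{6\gamma s}$. In both cases $C_0$ is independent of $\lambda$ and $k$.

**A finite upper constant exists.** Take $M=X$ and $\lambda=\epsilon=1$. By (A2)(a,b), the function $A^{B_3}_{e^{\gamma S}\mu}$ is almost surely bounded on $\bar B_1\times\bar B_1$. So Proposition 6 applies for a large enough $k=k_0$. It shows that for large $s$, with probability at least $1-e^{-s}$,
$$A^{B_3}_{e^{\gamma s}\mu}\le k_0\big(2e^{\xi s}D^{B_2}+e^{3\xi s/4}\big)\quad\text{on }\bar B_1\times\bar B_1.\tag{8}$$

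**A positive lower constant exists.** Take $M=Y$, $\epsilon=1$ and $k=1+\log\lambda$. For small $\delta$, with high probability $Y_S^{B_3}(x,y)\le1$ whenever $x,y\in\bar B_1$ and $|x-y|\le\delta$. For the remaining pairs, $X^{B_2}_0\to\infty$ uniformly by (A3). So Proposition 6 applies for large $\lambda$.

Let $\overline\kappa$ be the least upper constant and $\underline\kappa$ the greatest lower constant. Since $D^{B_2}=D^{B_3}$ for nearby points of $\bar B_1$, we have $0<\underline\kappa\le\overline\kappa<\infty$.

If $\underline\kappa=\overline\kappa$, Theorem 5 follows. Indeed, apply the two bounds in large discs, and use that $D^{B_R}=D$ on $K\times K$ for large $R$.

**We now assume, for a contradiction, that $\underline\kappa<\kappa_0<\overline\kappa$.** Put $b=b_\lambda=a_\lambda/\kappa_0$. A *type* is one of the ordered pairs $(M,N)=(b,D)$ or $(D,b)$. Given $\beta,\zeta>0$, a field on $B_3$ has a *pattern* of type $(M,N)$ if
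$$\sup_{\bar B_1\times\bar B_1}D^{B_2}\le\beta,\quad\text{and}\quad N^{B_2}(u,v)+\zeta\le M^{B_3}(u,v)\ \text{ for some }u,v\in\bar B_1 .$$

**Lemma 7.** For all $\beta,C>0$ there are $\zeta,q_1,\lambda_1>0$ with the following property. Let $\mathring h$ be a zero-boundary GFF on $B_4$, and let $\mathfrak h$ be a harmonic function with $|\mathfrak h|\le C$ on $B_{7/2}$. For each $\lambda\ge\lambda_1$ and each type, $\mathring h+\mathfrak h$ has a pattern of that type with probability at least $q_1$.

*Proof.* Take $k=\kappa_0\lambda^{1/d}$ with $\lambda$ large, so that $X_s=e^{\xi s}b_{\lambda e^{\gamma s}}$.

We first check the short-range condition uniformly in $\lambda$. Only the case $M=X$ with $\lambda>e^{6\gamma s}$ remains. Cover $\bar B_2$ by the half-size copies of finitely many discs $B$ of radius $1/8$ centred in $\bar B_2$. For large $C_0$, with probability $1-O(e^{-2s})$ each such $B$ has three properties:

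- $\ell(B)\le s$;
- (8) holds for $h^B$ with $2s+\gamma^{-1}\log\lambda$ in place of $s$;
- $D_{h^B}^{B_2}\le e^{-2\xi s}$ for points of $\bar B_1$ at distance at most $8e^{-C_0s}$.

For the pairs in (2), monotonicity then gives
$$X_s^{B_3}\le k^{-1}k_0\big(2\lambda^{1/d}+\lambda^{3/(4d)}e^{3\xi s/2}\big)\le3k_0/\kappa_0 ,$$
as required.

Choose $\epsilon$ with $(1+\epsilon)\underline\kappa<\kappa_0<\overline\kappa/(1+\epsilon)$. The conclusion of Proposition 6 is then false for both types, so its hypothesis fails. Thus for each type and each large $\lambda$ there is $s\in[0,S]$ with $\mathbb P(G(s,1)^c)\ge e^{-S}$.

Apply this with $\lambda e^{-\gamma S'}$ in place of $\lambda$, where $S'$ is a large constant depending on $\beta$. By Weyl scaling, the field $h+s-S'$ has a pattern at $\lambda$, with $\zeta=e^{-\xi S'}$, with probability at least $e^{-S}/2$.

On $B_4$, this field is $\mathring h$ plus an independent harmonic function. So there is a deterministic harmonic $\mathfrak h'$, bounded on $B_{7/2}$ uniformly in $\lambda$, such that $\mathring h+\mathfrak h'$ has a pattern with probability at least $e^{-S}/4$. Let $\psi\in C_c^\infty(B_{7/2})$ equal $1$ on $B_3$. By Cameron–Martin and Cauchy–Schwarz, the probability for $\mathring h+\mathfrak h$ is at least
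$$(e^{-S}/4)^2\exp\big(-\|\psi(\mathfrak h-\mathfrak h')\|_\nabla^2\big).$$
This is bounded below uniformly. ∎

## 5. The two constants are equal

### 5.1 Chains

Put $C_*=\overline\kappa/\underline\kappa$. For every fixed disc $B$ and all $M,M'\in\{b,D\}$,
$$M'^{\,3B}\le C_*M^{2B}+o(1)\quad\text{on }\bar B\times\bar B.\tag{9}$$
By (F3), the errors in (A2) for $b$ are $o(1)$. These statements also hold for any fixed Cameron–Martin shift of $h$.

A *$\delta$-chain* is a sequence $x_0,\dots,x_n$ together with discs $B^{(i)}$ of radius $\delta$, centred in $\delta\mathbb Z^2$, such that $x_{i-1},x_i\in\bar B^{(i)}$. Its *$M$-weight* is $\sum_iM^{2B^{(i)}}(x_{i-1},x_i)$. For fixed small $\delta$ we have three facts.

- **(C1)** If $M^U(x,y)$ stays bounded as $\lambda\to\infty$, there is a $\delta$-chain with points in $U$, from $x$ to a point within $3\delta$ of $y$. It has boundedly many steps and $M$-weight at most $M^U(x,y)+o(1)$.
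- **(C2)** Suppose a chain has boundedly many steps and $M$-weight $w$, and a convex open set $W$ contains all its tripled discs. Then its endpoints satisfy $M^W\le w+o(1)$ and $M'^{\,W}\le C_*w+o(1)$.
- **(C3)** If a path of bounded $D$-length $l$ stays a fixed distance inside $W$, then its endpoints satisfy $b^W\le C_*l+o(1)$.

For (C1), cut repeatedly at the disc whose centre is nearest to the current point. Each step has Euclidean size at least $\delta/4$, so its weight is bounded below by (9). Fact (C2) follows from (9) and the triangle inequality. For (C3), divide the path into a chain.

### 5.2 Inserting patterns into a geodesic

Let $P:[0,T]\to\bar B_1$ be a measurably chosen unit-speed $D$-geodesic from $0$ to $\partial B_1$. By (F2), $\mathbb ET<\infty$. Put
$$\Psi_\lambda(t,t')=b_\lambda^{B_3}(P(t),P(t')).$$
When $\bar B(z,30r)\subset B_1\setminus\{0\}$, put
$$\phi=h(r\,\cdot+z)-h_{25r}(z),\qquad\sigma=\sigma(z,r)=r^{\xi Q}e^{\xi h_{25r}(z)},\qquad\mathbb A=\{1<|w|<30\}.$$
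The law of $\phi$ does not depend on $(z,r)$.

Given $c_1>0$, say that there is a *kink* at $(z,r)$ if some closed interval $I$ has the following properties:

- $P(I)\subset\bar B(z,20r)$ and $c_1\sigma\le|I|\le\sigma$;
- on $I\times I$, the function $\Psi_\lambda(t,t')-|t-t'|$ takes a value at least $c_1\sigma$ and a value at most $-c_1\sigma$.

**Proposition 8.** For each $q<1$ there are $c_0,c_1,c_2>0$ and an event $\mathcal R=\mathcal R(z,r)$, given by a fixed condition on $\phi|_{\mathbb A}$, with $\mathbb P(\mathcal R)\ge q$ and the following properties. On $\mathcal R$, the geodesic $P$ spends time at most $\sigma/c_0$ in $B(z,r)$. Moreover, for every $(z,r)$ as above,
$$\liminf_{\lambda\to\infty}\mathbb E[\sigma;\ \text{kink at }(z,r)]\ \ge\ c_2\,\mathbb E[\sigma;\ \mathcal R,\ P\text{ meets }B(z,r)].$$

*Proof.* Work in the coordinates of $\phi$, and divide $D$ and $b$ by $\sigma$. They become the metric of $\phi$ and its normalized cost at parameter $\lambda\sigma^d$. Let $x$, $E$ and $U$ be the images of $0$, $\partial B_1$ and $B_3$. Let $\Omega=\mathbb C\setminus\bar B_{15}$. Let $\mathcal F$ be generated by the field outside the two discs $B(\pm10,4)$. Note that $\sigma$ is $\mathcal F$-measurable.

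**Step 1: regularity.** Let $\mathcal R_1\in\mathcal F$ be the event that:

- the distance across $\{16<|w|<19\}$ is at least $c_0$;
- the diameter of $\partial B_2$ within $\{1<|w|<3\}$ is at most $1/c_0$;
- the harmonic parts of $\phi$ in $B(\pm10,4)$ are bounded by $1/c_0$ on $B(\pm10,7/2)$.

Choose $c_0\le1$ so that $\mathbb P(\mathcal R_1^c)\le(1-q)/2$. The second condition gives the stated bound on the time spent by $P$.

Put $\beta=c_0/(100C_*^3)$, and take $\zeta,q_1,\lambda_1$ from Lemma 7 with $C=1/c_0$. Let $\Pi_\lambda$ be the event that there is a pattern of type $(b,D)$ centred at $-10$ and one of type $(D,b)$ centred at $10$. By the Markov property,
$$\mathbb P(\Pi_\lambda\mid\mathcal F)\ge q_1^2\quad\text{on }\mathcal R_1\cap\{\lambda\sigma^d\ge\lambda_1\}.\tag{10}$$

Let $x',y'\in\partial B_{20}$ be $D$-closest to $x$ and to $E$ respectively. Put
$$\Delta=D(x,x')+D(y',E),\qquad\mathcal H=\{D^\Omega(x,E)\ge\Delta+c_0\}\in\mathcal F .$$
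If $\mathcal R_1$ holds and $P$ meets $B_1$, then $\mathcal H$ holds. On $\mathcal H$ we have $D^\Omega(x',y')\ge c_0$.

Let $\mathcal R_2$ be the event that for all $u$ with $3\le|u|\le24$ and all $t\le1/2$:

- any two points of $\bar B(u,t)$ are joined within $\bar B(u,t)$ by a path of length at most $\omega(t)$;
- $D(u,\partial B(u,t))\ge\omega_-(t)$.

We can choose deterministic increasing positive functions $\omega,\omega_-$, with $\omega(0+)=0$, so that $\mathbb P(\mathcal R_2^c)\le(1-q)q_1^2/8$. For the first condition, sum (F3) along radii.

In Steps 2–5 we assume $\mathcal H\cap\mathcal R_2\cap\Pi_\lambda$ and take $\lambda$ large. We construct a deterministic finite family of functions $f$, independent of $z,r,\lambda$, such that $\phi+f$ has a kink for one of them.

**Step 2: moving the endpoints of a pattern near the boundary of a convex set.** Consider either pattern. Let its type be $(M,N)$ and its points be $u,v$, and let $V=B(\pm10,3)$ be its disc. By (9), $M^V(u,v)\le C_*\beta+o(1)$.

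Fix a small $\delta_1$ with $C_*\omega(2\delta_1)\le\zeta/8$. Let $\delta\le\delta_1/100$, to be chosen below. By (C1), there is a $\delta$-chain in $B(\pm10,2)$ from $u$ to within $3\delta$ of $v$, with $N$-weight at most $M^V(u,v)-\zeta+o(1)$.

We split this chain into two end portions of Euclidean diameter at most $\delta_1$, and *pieces* of diameter greater than $\delta_1$. The endpoints of each piece will be extreme points of its convex hull.

The whole chain has diameter greater than $\delta_1$, by (C3) and the bound $M^V(u,v)\ge\zeta$. Take $i<j$ realizing this diameter, and make $x_i,\dots,x_j$ a piece. The point $x_i$ is also extreme for $x_0,\dots,x_i$. If this remainder has diameter greater than $\delta_1$, take $i'<j'\le i$ realizing its diameter, and make $x_{i'},\dots,x_i$ a piece. Continue in this way, and do the same at the other end.

By (C2), each piece has weight at least $\omega_-(\delta_1)/C_*-o(1)$. So the number of pieces is at most a constant $m_0$ that does not depend on $\delta$. By (C3), the end portions contribute at most $\zeta/4+o(1)$ in the triangle inequality for $M^V(u,v)$. Hence some piece has endpoints $u',v'$ such that $M^V(u',v')$ exceeds its $N$-weight by at least $\zeta':=\zeta/(2m_0)$.

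Let $W$ be the convex hull of the tripled discs of this piece. By (C2),
$$N^W(u',v')\le M^V(u',v')-\zeta'+o(1),\qquad\max(D^W,b^W)(u',v')\le C_*^2\beta+o(1).\tag{11}$$
For a given $\delta$, there are finitely many possible sets $W$. By extremality, $u'$ and $v'$ are within $4\delta$ of $\partial W$.

Since $M^V(u',v')\ge\zeta'$ and $D^\Omega(x',y')\ge c_0$, both $|u'-v'|$ and $|x'-y'|$ are at least a constant $\delta_2\in(0,1)$ that does not depend on $\delta$. Now fix $\delta\le\min(\delta_1,\delta_2)/100$ so small that
$$\bar\omega:=\omega(15\delta)\le\frac{\min(\zeta',c_0)}{100C_*}.$$

**Step 3: the shift.** Let $W_-$ and $W_+$ be the convex sets obtained from the two patterns. Define three *rooms*:
$$Z_0=\mathbb C\setminus B_{20},\qquad Z_2=\overline{W_-},\qquad Z_4=\overline{W_+}.$$
Fix a finite $\delta$-net on the boundary of each possible room. Choose closed discs $O_0,\dots,O_5$ of radius $5\delta$, centred at net points of the corresponding rooms, as follows. We require $x'\in O_0$ and $y'\in O_5$. The discs $O_1,O_2$ contain the points $u',v'$ of $W_-$, and $O_3,O_4$ contain those of $W_+$. The discs $3O_j$ are disjoint.

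There are finitely many such configurations. For each one we make the following deterministic choices.

Join $O_0$ to $O_1$, $O_2$ to $O_3$, and $O_4$ to $O_5$ by disjoint arcs that avoid the rooms, $\bar B_4$ and the other discs $O_j$. This is possible because an arc joining two different boundary components of a planar domain does not disconnect it. Cover the arcs by finitely many very small closed discs, disjoint from the rooms and from $\bar B_4$.

This gives three disjoint connected *corridors* $Z_1,Z_3,Z_5$. Each consists of the small discs along one arc together with its two end discs. With indices modulo $6$, we have $Z_j\cap Z_{j+1}\subset O_j$, and non-consecutive sets are disjoint. Put $Z=\bigcup_jZ_j$, and write $Z^{+\epsilon}$ for a closed $\epsilon$-neighbourhood.

Choose $\epsilon\le\delta$ so small that:

- non-consecutive sets are more than $10\epsilon$ apart;
- the small discs are more than $10\epsilon$ from the rooms;
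- $Z_j^{+2\epsilon}\cap Z_{j+1}^{+2\epsilon}\subset2O_j$ for all $j$.

A path *crosses* $Z_j$ if it has a subpath in $Z_j^{+2\epsilon}$ joining $Z_{j-1}^{+2\epsilon}$ and $Z_{j+1}^{+2\epsilon}$. A path in $Z^{+\epsilon}$ can get from one of the six sets to another only by crossing all those in between, in one of the two cyclic directions.

Let $f_0$ be Lipschitz with values in $[-L_0,0]$, equal to $-L_0$ on the small discs, and zero outside their $\epsilon$-neighbourhood. Put
$$f=f_0+L\min(\operatorname{dist}(\cdot,Z),\epsilon).$$
Then $f\le0$ on $Z$, $f=0$ on the rooms, and $f\ge0$ within $9\epsilon$ of the rooms. Also $f$ is constant on $B_3$. A tilde will denote quantities for the field $\phi+f$ in the domain $U$.

If $L_0$ and then $L$ are large enough, the following hold on $\mathcal R_2$.

- **(W1)** Any two points of a corridor are joined within it by a path of $\tilde D$-length at most $3\bar\omega$.
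- **(W2)** A path of $\tilde D$-length at most $c_0$ that starts in $Z$ stays in $Z^{+\epsilon}$.
- **(W3)** A path of $\tilde D$-length at most $c_0$ that crosses a corridor has a point joined to that corridor, within $B_{21}$, by a path of $\tilde D$-length at most $\bar\omega$.

For (W1), each end disc contributes at most $\bar\omega$, and the small discs contribute $O(e^{-\xi L_0})$ in total. For (W2), leaving $Z^{+\epsilon}$ requires length at least $e^{\xi(L\epsilon/2-L_0)}\omega_-(\epsilon/2)$.

For (W3), the crossing has a point at distance at least $5\epsilon$ from both adjacent rooms. From there it needs $D$-length at least $\omega_-(\epsilon)$ to move a distance $\epsilon$. So this portion contains a point $w$ with $e^{\xi f(w)}\le c_0/\omega_-(\epsilon)$. For large $L$, the point $w$ is then within distance $C'/L$ of the corridor, with $C'$ independent of $L$. On $\bar B(w,C'/L)$ we have $f\le2C'$. So $w$ is joined to the corridor by a path of length at most $e^{2\xi C'}\omega(C'/L)$, which tends to $0$ as $L\to\infty$.

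**Step 4: the new geodesic crosses all three corridors.** Follow the route through $Z_1,\dots,Z_5$. By (W1) and (11),
$$\tilde D(x,E)\le\Delta+9\bar\omega+2C_*^2\beta+o(1)\le\Delta+c_0/4 .$$
Let $\tilde P$ be any geodesic from $x$ to $E$ for $\phi+f$. Since $f=0$ on $Z_0$, the part of $\tilde P$ between its first and last visits to $\bar B_{20}$, if any, has length at most $c_0/4$. By (W2), $\tilde P\subset Z^{+\epsilon}$. So each excursion of $\tilde P$ away from $Z_0^{+2\epsilon}$ has its endpoints in $2O_0\cup2O_5$.

Suppose every excursion has both endpoints in the same one of these two discs. Take the first excursion, and the last excursion based at the same disc. Replace everything from the start of the former to the end of the latter by a path inside that disc. Do the same for the remaining excursions, which are based at the other disc. The new path lies in $\Omega$, and $f\ge0$ on its retained parts. So
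$$D^\Omega(x,E)\le\Delta+c_0/4+2\bar\omega,$$
contradicting $\mathcal H$.

Hence some excursion, with time interval $I$, joins $2O_0$ and $2O_5$. It lies in $\bar B_{20}$, has $|I|\le c_0/4$, and crosses all three corridors. For $j=1,3,5$, let $w_j\in\tilde P(I)$ be the point given by (W3) for $Z_j$.

**Step 5: the patterns survive.** Consider $W=W_-$, with its type $(M,N)$ and its points $u',v'$. By (W1), (W3) and (C3), both $\tilde D$ and $\tilde b$ are at most $4C_*\bar\omega+o(1)$ on the pairs $(w_1,u')$ and $(v',w_3)$. Since $f=0$ on $W$,
$$\tilde N(w_1,w_3)\le N^W(u',v')+8C_*\bar\omega+o(1),\qquad\tilde M(w_1,w_3)\ge\tilde M(u',v')-8C_*\bar\omega-o(1).\tag{12}$$

By (11), $\tilde M(u',v')\le C_*^2\beta+o(1)$. Take an $(\epsilon/10)$-chain for $\tilde M(u',v')$ as in (C1). By (9), its consecutive points can be joined, inside the tripled discs, by paths of total $\tilde D$-length at most $C_*^3\beta+o(1)<c_0/4$. By (W2), the resulting path stays in $Z^{+\epsilon}$. Complete it by a segment to $v'$. It runs from $Z_1$ to $Z_3$, so it crosses $Z_j$ for $j=0$ or $j=2$.

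The steps used by this crossing form a subchain joining $3O_{j-1}$ and $3O_j$. Its tripled discs lie in $Z_j^{+3\epsilon}$, where $f\ge0$. So its weights and lengths for $\phi$ are at most those for $\phi+f$.

If $j=0$, we get $D^\Omega(x',y')\le c_0/4+2\bar\omega$, which contradicts $\mathcal H$. So $j=2$, and (C2) and (C3) give
$$M^V(u',v')\le\tilde M(u',v')+2C_*\bar\omega+o(1).$$
Combining this with (11) and (12), we obtain
$$\tilde M(w_1,w_3)-\tilde N(w_1,w_3)\ge\zeta'-18C_*\bar\omega-o(1)\ge\zeta'/2 .$$

The same argument applies to $W_+$ and $(w_3,w_5)$, with the opposite type. Along $\tilde P$, the distance $\tilde D$ is the elapsed time. In particular $|I|\ge\zeta'/2$. Thus $\phi+f$ has a kink with $c_1=\zeta'/2$.

**Step 6: change of measure.** For each $f$ in our finite family, $\nabla f$ is compactly supported in $\mathbb A$. So $(\phi,f)_\nabla$ is determined by $\phi|_{\mathbb A}$. Let $\mathcal R_3$ be the event that
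$$(\phi,f)_\nabla+\tfrac12\|f\|_\nabla^2\le C_3\quad\text{for all these }f.$$
Choose $C_3$ so that $\mathbb P(\mathcal R_3^c)\le(1-q)q_1^2/8$. Define
$$\mathcal R=\mathcal R_1\cap\{\mathbb P(\mathcal R_2^c\cup\mathcal R_3^c\mid\mathcal F)\le q_1^2/2\}.$$
This event belongs to $\mathcal F$. By the Markov property, it is determined by $\phi|_{\mathbb A}$. By Markov's inequality, it has probability at least $q$. By (10),
$$\liminf_{\lambda\to\infty}\mathbb E[\sigma;\ \mathcal H\cap\mathcal R_2\cap\mathcal R_3\cap\Pi_\lambda]\ge\tfrac12q_1^2\,\mathbb E[\sigma;\ \mathcal R\cap\mathcal H].$$
On the event on the left, once $\lambda$ exceeds an almost surely finite threshold, $\phi+f$ has a kink for some $f$ in the family. Adding $f$ does not change $\sigma$. So the Cameron–Martin formula gives
$$\mathbb E[\sigma;\ \mathcal R_3,\ \phi+f\text{ has a kink}]\le e^{C_3}\,\mathbb E[\sigma;\ \text{kink}].$$
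Summing over the finite family proves the proposition. ∎

### 5.3 The contradiction

Take $q$ from (F4). For $j\ge2$, let $\mathcal Z_j=\frac{r_j}4\mathbb Z^2\cap\{1/5\le|z|\le3/5\}$, and put
$$\Sigma_{j,\lambda}=\sum_{z\in\mathcal Z_j}\sigma(z,r_j)\,\mathbf 1\{\text{kink at }(z,r_j)\}.$$

**Kinks are frequent.** For each $w\in\mathcal Z_n$, apply (F4) to the events $\mathcal R(z,r_j)$, where $z$ is the point of $\frac{r_j}4\mathbb Z^2$ nearest to $w$. Since $e^{10}>100^2$, a union bound and Borel–Cantelli give the following. Almost surely, for large $n$, every point of $\{1/4\le|u|\le1/2\}$ lies, for at least $n/3$ values of $j\in[2,n]$, in a disc $B(z,r_j)$ with $z\in\mathcal Z_j$ for which $\mathcal R(z,r_j)$ holds.

The geodesic spends positive time in this annulus, and time at most $\sigma/c_0$ in each such disc. Integrating over time and using Fatou's lemma, we get
$$\limsup_{j\to\infty}\sum_{z\in\mathcal Z_j}\mathbb E[\sigma;\ \mathcal R(z,r_j),\ P\text{ meets }B(z,r_j)]>0 .$$
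By Proposition 8,
$$\limsup_{j\to\infty}\ \liminf_{\lambda\to\infty}\ \mathbb E\Sigma_{j,\lambda}>0.\tag{13}$$

**Kinks are rare.** Extend $P$ by a constant after time $T$. Up to $o(1)$, the function $\Psi_\lambda$ satisfies the triangle inequality and is at most $C_*|t-t'|$. So it is within $o(1)$ of a function $\hat\Psi_\lambda$ that is $C_*$-Lipschitz in each variable.

By Arzelà–Ascoli, along some sequence $\lambda_n\to\infty$, the triple consisting of $T$, the family $(\sigma(z,r_j))_{j,z}$, and $\hat\Psi_{\lambda_n}$ converges in law. In the limit, the last component is a pseudometric $\Psi\le C_*|t-t'|$.

Let $\Xi_j(\Psi)$ be the union of the closed intervals $I\subset[0,T]$ with the following property. For some $z\in\mathcal Z_j$, writing $\sigma=\sigma(z,r_j)$, we have $|I|\le\sigma$, and $\Psi(t,t')-|t-t'|$ takes on $I\times I$ a value at least $c_1\sigma/2$ and a value at most $-c_1\sigma/2$.

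The discs $\bar B(z,20r_j)$ have bounded overlap, and the interval of a kink has length at least $c_1\sigma$. So $\Sigma_{j,\lambda}\le CT$ always, and $\Sigma_{j,\lambda}\le C\,\mathrm{Leb}\,\Xi_j(\hat\Psi_\lambda)$ for large $\lambda$. Here $C$ does not depend on $j$.

The conditions defining $\Xi_j$ are closed. So $\mathrm{Leb}\,\Xi_j$ is an upper semicontinuous function of the triple, and it is at most $T$. Hence
$$\limsup_{n\to\infty}\mathbb E\Sigma_{j,\lambda_n}\le C\,\mathbb E\,\mathrm{Leb}\,\Xi_j(\Psi).$$

Since $Q>2$, a Gaussian union bound shows that $\max_{z\in\mathcal Z_j}\sigma(z,r_j)\to0$ almost surely. By (F5), for almost every $t$ and all intervals $I\ni t$,
$$\Psi(u,u')-|u-u'|=(v(t)-1)|u-u'|+o(|I|)\quad\text{on }I\times I,\text{ as }|I|\to0 .$$
The main term has a fixed sign. So almost every $t$ belongs to only finitely many of the sets $\Xi_j(\Psi)$. By dominated convergence, $\mathbb E\,\mathrm{Leb}\,\Xi_j(\Psi)\to0$.

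This contradicts (13). Therefore $\underline\kappa=\overline\kappa$, and Theorem 5 is proved. ∎

## 6. Two costs

### 6.1 Liouville graph distance: proof of Theorem 3

Let $A^U_\nu(x,y)$ be the least number of open discs, contained in $U$ and of $\nu$-mass at most $1$, whose union contains a path from $x$ to $y$. Rational discs suffice, so this is measurable. Properties (A1) and (A2)(a,b) are immediate. Property (A3) follows from the lower mass bound in (F3).

For cutting, let $B$ have radius $r$. Take a minimal chain of discs from $x$ to $y$, and a polygonal path with one segment in each disc. Let $w$ be the first point of this path on $\partial B$.

Consider the discs used up to $w$ that are not contained in $2B$. They meet $\bar B$ and have radius at least $r/2$. Non-consecutive discs of a minimal chain are disjoint, so there are boundedly many of them. In each such disc $O$, any two points of $O\cap\bar B$ can be joined through boundedly many discs of radius $r/4$ contained in $O\cap2B$. This proves (c) with a bounded error.

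So $A$ is a cost, and $\mathrm{LGD}_{1/\lambda}\le A^U_{\lambda\mu}$. For large $\lambda$, every disc of mass at most $1/\lambda$ that meets $\bar B_R$ lies in $B_{2R}$. So for $x,y\in B_R$,
$$\mathrm{LGD}_{1/\lambda}(x,y)\ge\min_{w\in\{y\}\cup\partial B_R}A_{\lambda\mu}^{B_{2R}}(x,w).$$
Given a compact $K$, choose $R$ such that $K\subset B_R$ and $D(K,\partial B_R)$ exceeds the $D$-diameter of $K$. Theorem 5 and monotonicity in the domain now give Theorem 3. ∎

### 6.2 The resolvent

Let $\mathsf B$ be planar Brownian motion, $\tau_U$ its exit time from $U$, and $F$ the additive functional with Revuz measure $\nu$. Let $g^U_\nu$ be the Green function of $-\frac12\Delta+\nu$ in $U$, extended by zero.

Our measures are locally in the Kato class, so the following standard facts apply [6]. The function $g^U_\nu$ is symmetric, positive in $U$, and continuous off the diagonal. It decreases in $\nu$. It satisfies the resolvent identity $g^U_\nu=g_0^U-g_0^U\nu g_\nu^U$. For regular open $V\subset U$,
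$$g^U_\nu(x,y)=g^V_\nu(x,y)+E_x\big[e^{-F(\tau_V)}g^U_\nu(\mathsf B_{\tau_V},y)\big].\tag{14}$$

**Lemma 9.** Put $\bar g=\min(g,1)$. Then $A^U_\nu=-\log\bar g^U_\nu$ is a cost.

*Proof.* Property (A1) holds because planar Green functions are scale invariant. Assume the hypotheses of (A2), with $\rho_0$ small. We have $g^U_\nu\le g_0^U\le C\log(1/\rho)$ for points at distance at least $\rho^2$.

*Property (a).* Suppose $B(y,\rho)\subset U$ and $w,w'\in\bar B(y,4\rho^2)$. The resolvent identity in $B(y,\rho)$ and lightness give
$$g^U_\nu(w,w')\ge\tfrac1\pi\log(1/\rho)-C\ge1.\tag{15}$$

*Property (b).* We first show that
$$\bar g_\nu^U(w,z)\ge c\,\bar g_\nu^U(y,z)\quad\text{for }|w-y|\le\rho^2.\tag{16}$$
If $|z-y|\le4\rho^2$, this follows from (15). Otherwise let $V=B(y,2\rho^2)$. The explicit Green and Poisson kernels of the disc give
$$E_w[F(\tau_V)\mid\mathsf B_{\tau_V}]\le C\int_V\log\frac{8\rho^2}{|w-u|}\,\nu(du)\le1 .$$
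By (14) and Jensen's inequality, $g_\nu^U(\cdot,z)$ is within a factor $e$, on $\bar B(y,\rho^2)$, of a positive harmonic function on $V$. Harnack's inequality gives (16).

If $|x-y|\le\rho^2$, then (16) gives (b). Otherwise apply (14) with $V=U\setminus\bar B(y,\rho^2)$. With $\psi=E_x[e^{-F(\tau_V)};\tau_V<\tau_U]$, we get
$$g^U_\nu(x,y)\le C\psi\log(1/\rho),\qquad g^U_\nu(x,z)\ge c\,\psi\,\bar g^U_\nu(y,z).$$
Together these give (b).

*Property (c).* Apply (14) with $V=B\cap U$. Divide $\partial B$ into $O(\rho^{-2})$ closed arcs of diameter at most $\rho^2$. For one arc $I$,
$$g_\nu^U(x,y)\le C\rho^{-2}\pi_I\,g^U_\nu(w,y),\qquad\pi_I=E_x[e^{-F(\tau_B)};\mathsf B_{\tau_B}\in I],$$
where $w\in I\cap U$ maximizes $g^U_\nu(\cdot,y)$ on $I$. By (14) and (15) in $2B$, we have $\pi_I\le\bar g_\nu^{2B}(x,w)$. Also $g_\nu^U(w,y)\le C\log(1/\rho)\,\bar g^U_\nu(w,y)$. This proves (c).

*Property (A3).* Let $\nu=\lambda\mu$ and $t=\lambda^{-\alpha}$, with $\lambda$ large. By (F3), for each $w\in B_2$ there is a probability measure $\nu'\le\nu$ carried by $B(w,t)$. Let $F'$ be its additive functional at the exit time of $B(w,2t)$. Then $E_wF'\ge c$, and by lightness $\sup_uE_uF'\le L:=C\log\lambda$. The Markov property gives $E_w(F')^2\le2LE_wF'$. Therefore
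$$E_w[1-e^{-F'}]\ge E_w[1-e^{-F'/(2L)}]\ge\frac{E_wF'}{4L}\ge\frac{c'}{\log\lambda}.$$
If $|x-y|\ge\delta$, the motion from $x$ needs at least $\delta/(5t)$ such exits to reach $B(y,\delta/2)$. So $g_\nu^{B_2}(x,y)\le C_\delta\exp(-c\delta\lambda^\alpha/\log\lambda)$. ∎

## 7. Proofs of Theorem 1 and Corollary 2

Let $\kappa$ be the constant of Theorem 5 for the cost in Lemma 9. Fix a realization of $h$ for which Theorem 5 holds and the bounds in (F3) hold at all small scales. Constants may now depend on this realization.

By time change,
$$g^U_{\lambda\mu}=\int_0^\infty e^{-\lambda t}p^U_t\,dt.$$
As $U\uparrow\mathbb C$, this increases to $g_\lambda:=\int_0^\infty e^{-\lambda t}p_t\,dt$. We also use the eigenfunction expansion $p^U_t(x,y)=\sum_ne^{-\lambda_nt}\varphi_n(x)\varphi_n(y)$; see [1, 4].

Fix a closed disc $K$. Choose $R$ such that $K\subset B_{R/2}$ and $D(K,\partial B_R)$ exceeds the $D$-diameter of $K$.

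**Step 1: the whole-plane resolvent.** Let $y\in K$ and $U\supset B_{2R}$, and put $m=\max_{\partial B_R}g_\mu^U(\cdot,y)$. By (14), $g_\mu^U(\cdot,y)\le m$ outside $B_R$. Applying (14) with $V=B_{2R}$ gives $m\le C+\vartheta m$, where
$$\vartheta=\max_{w\in\partial B_R}E_we^{-F(\tau_{B_{2R}})}<1$$
and $F$ is now the functional of $\mu$. Hence, uniformly in $U$,
$$g^U_\mu(w,y)\le C+\log_+(1/|w-y|).\tag{17}$$

For $x,y\in K$ and large $\lambda$, (14), (17) and the bound on $\pi_I$ in Lemma 9 give
$$g_\lambda(x,y)\le g^{B_R}_{\lambda\mu}(x,y)+CE_xe^{-\lambda F(\tau_{B_R})}\le g^{B_R}_{\lambda\mu}(x,y)+\lambda^C\max_{w\in\partial B_R}g^{B_{2R}}_{\lambda\mu}(x,w).$$
Also $g_\lambda\ge g^U_{\lambda\mu}$ for every $U$. Theorem 5 and the choice of $R$ now prove (1).

**Step 2: two polynomial estimates.** By (17) and the bound $\int g_\mu^U(y,\cdot)\,d\mu\le1$,
$$\sum_n(1+\lambda_n)^{-2}\varphi_n(y)^2=\int g^U_\mu(y,w)^2\mu(dw)\le C .$$
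By Cauchy–Schwarz, for $x,y\in K$, $t\le1$ and $j\ge0$, uniformly in $U$,
$$|\partial_t^jp^U_t(x,y)|\le C_jt^{-j-2}.\tag{18}$$

Now take $U=B_{2R}$. The expansion and the upper mass bound in (F3) give, for $w,y\in K$,
$$|p_s^U(w,y)-p_s^U(y,y)|\le Cs^{-2}\|g_0^U(w,\cdot)-g^U_0(y,\cdot)\|_{L^2(\mu)}\le Cs^{-2}|w-y|^{\alpha/2}.$$
Also $p^U_s(y,y)\ge p^U_1(y,y)\ge2c>0$ for $y\in K$ and $s\le1$. So there is $C_4$ such that, for small $t$,
$$p_s(w,y)\ge c\quad\text{whenever }t^2\le s\le1\text{ and }|w-y|\le t^{C_4}.\tag{19}$$

**Step 3: the upper bound.** To prove locally uniform convergence, it suffices to consider sequences $t\to0$ and $(x_t,y_t)\to(x,y)$, with $x,y$ in the interior of $K$. Put
$$\Lambda=t^{-1/(d-1)},\qquad a=\kappa D(x,y),\qquad\theta_*=(a/d)^{d/(d-1)},$$
and
$$\mathcal I=\sup_{\theta>0}(a\theta^{1/d}-\theta)=(d-1)\theta_* .$$
We must show that $\Lambda^{-1}\log p_t(x_t,y_t)\to-\mathcal I$.

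If $a=0$, the upper bound follows from (18). Suppose $a>0$, and let $\psi(u)=p^U_{tu}(x_t,y_t)$ on $[1/2,1]$. Apply (1) with $\lambda=\theta_*\Lambda^d$, so that $\lambda t=\theta_*\Lambda$. This gives
$$\|\psi\|_1\le t^{-1}e^{\lambda t}g_\lambda(x_t,y_t)=e^{-\Lambda(\mathcal I+o(1))}.$$
The Gagliardo–Nirenberg inequality on an interval states that
$$\|\psi\|_\infty\le C_j\big(\|\psi\|_1+\|\psi\|_1^{j/(j+1)}\|\psi^{(j)}\|_\infty^{1/(j+1)}\big).$$
Use (18) and let $U\uparrow\mathbb C$. We get
$$\limsup\Lambda^{-1}\log p_t(x_t,y_t)\le-\frac j{j+1}\,\mathcal I.$$
Now let $j\to\infty$.

**Step 4: the lower bound.** This is the usual exponential Tauberian argument. Define a measure on $(0,\infty)$ by
$$m_t(du)=P_{x_t}\big(\mathsf Z_{tu}\in B(y_t,t^{C_4})\big)\,du .$$
For every $\theta>0$, (1) and (F3) give
$$\int e^{-\theta\Lambda u}\,m_t(du)=t^{-1}\int_{B(y_t,t^{C_4})}g_{\theta\Lambda^d}(x_t,w)\,\mu(dw)=e^{-\Lambda(a\theta^{1/d}+o(1))}.\tag{20}$$
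This also holds when $a=0$. In that case the left side is at most $1/(\theta\Lambda)$, and the lower bound follows from Theorem 5, which is uniform up to the diagonal.

Fix $\theta>\theta_*$, and put $u_\theta=(a/d)\theta^{1/d-1}<1$. This is the derivative of $a\theta^{1/d}$ in $\theta$. Apply Chernoff's bound, using (20) at values near $\theta$. It shows that the probability measure proportional to $e^{-\theta\Lambda u}m_t(du)$ concentrates at $u_\theta$. So for each $\epsilon\in(0,1-u_\theta)$,
$$m_t\big((0,u_\theta+\epsilon]\big)\ge\exp\big(\Lambda(\theta(u_\theta-\epsilon)-a\theta^{1/d}-o(1))\big).$$

By the semigroup property and (19), for $u\le u_\theta+\epsilon$ and small $t$,
$$p_t(x_t,y_t)\ge c\,P_{x_t}\big(\mathsf Z_{tu}\in B(y_t,t^{C_4})\big).$$
Integrate over $u$, and then let $\epsilon\downarrow0$. This gives
$$\liminf\Lambda^{-1}\log p_t(x_t,y_t)\ge-(1-1/d)\,a\,\theta^{1/d}.$$
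As $\theta\downarrow\theta_*$, the right side tends to $-\mathcal I$. Theorem 1 is proved. ∎

**Proof of Corollary 2.** The position of the bridge at time $ut$ has law
$$\frac{p_{ut}(x,w)\,p_{(1-u)t}(w,y)}{p_t(x,y)}\,\mu(dw).$$
Put $d'=d/(d-1)$. By Theorem 1, on compact sets this density is $\exp(-t^{-1/(d-1)}(c\,\Phi(w)+o(1)))$, where $c>0$ and
$$\Phi(w)=u^{1-d'}D(x,w)^{d'}+(1-u)^{1-d'}D(w,y)^{d'}-D(x,y)^{d'} .$$
By the triangle inequality and strict convexity, the continuous function $\Phi$ is nonnegative and vanishes exactly on the stated set.

It remains to control the region $|w|\ge R$. By the strong Markov property at the hitting time of $\bar B_R$, and lower semicontinuity of the heat kernel, such $w$ satisfy
$$p_{(1-u)t}(w,y)\le\sup\{p_s(w',y'):\ s\le t,\ |w'|=R,\ |y'-y|\le1\}.$$
For large $R$, Theorem 1 shows that the right side is $o(p_t(x,y))$. Since $\int p_{ut}(x,w)\,\mu(dw)\le1$, this region has vanishing probability. ∎
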